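\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\adj}{\operatorname{adj}}

\title[Stable isomorphism without the diagonal]{Equivalence of graph groupoids, and stable
isomorphism of graph $C^*$-algebras and Leavitt path algebras without the diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L05 (primary); 16S88, 22A22 (secondary)}
\keywords{Groupoid equivalence; stable isomorphism; graph algebra; Leavitt path algebra}

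\begin{document}

\begin{abstract}
We give a necessary and sufficient matrix condition for the groupoids of two countable
graphs to be equivalent. We use it to show that if no strongly connected component of
either graph has only finitely many edges, then stable isomorphism of the graph
$C^*$-algebras implies diagonal-preserving stable isomorphism. Morita equivalence of the
Leavitt path algebras has the same consequence provided only that every finite component
is a cycle. We deduce a Kirchberg--Phillips theorem for groupoids and Leavitt path
algebras of infinite graphs, and answer a question of Eilers and Ruiz about $\Oo_\infty$.
\end{abstract}

\maketitle

\section{Introduction}

A theorem of Carlsen, Ruiz and Sims \cite[Theorem~4.2]{CRS} identifies equivalence of the
groupoids of two directed graphs with diagonal-preserving stable isomorphism of their
$C^*$-algebras, and of their Leavitt path algebras. The diagonal is what allows the
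groupoid to be rebuilt from the algebra, and later refinements
\cite{CarlsenRout,Steinberg} retain it. It can be ignored for $^*$-isomorphisms over $\ZZ$
\cite{Carlsen}, and, by recent work of Bilich and Dor-On \cite{BilichDorOn}, for graded
Morita equivalence in the case of finite essential graphs. It cannot always be ignored for
$C^*$-algebras: the graph $E_2$ with one vertex and two loops and its Cuntz splice $E_{2-}$
have isomorphic $C^*$-algebras \cite{Rordam} but inequivalent groupoids
\cite{MatsumotoMatui}.

Graph groupoids have been classified for acyclic graphs \cite{Krieger}, and for finite
essential graphs \cite{MatsumotoMatui,CEOR} through the theory of flow equivalence
\cite{Franks,Boyle,BoyleHuang}. The results of S{\o}rensen \cite{Sorensen} and of Ruiz and
Tomforde \cite{RuizTomforde} cover simple algebras of graphs with finitely many vertices
and an infinite emitter, up to stable isomorphism. Outside the acyclic case these arguments
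use finitely many graph moves, and Eilers and Ruiz \cite{EilersRuiz} have isolated a
question about $\Oo_\infty$ that the usual moves cannot settle. We use infinitely many
moves, and obtain a criterion valid for all countable graphs. It shows that the words
``diagonal-preserving'' can be deleted from the theorem of Carlsen, Ruiz and Sims for all
graphs without finite strongly connected components, whatever their ideal structure
(Theorem~\ref{thm:main}). For Leavitt path algebras we can also allow components that are
cycles. At any other finite component we are left with one sign, and we do not know whether
a Morita equivalence can change it (Remark~\ref{rmk:open}).

\smallskip

In Section~\ref{sec:rows} we show that suitable row equivalences of adjacency matrices
lift to isomorphisms of Leavitt path algebras over $\ZZ$. In Section~\ref{sec:index} we
use Fredholm indices to extract a row equivalence from a stable isomorphism, and we compute
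its signs. We combine these results in Section~\ref{sec:consequences}. There we also deduce
the Abrams--Tomforde conjectures \cite{AbramsTomforde} for the graphs just described,
classify the groupoids of purely infinite simple graphs with an infinite component by
$K$-theory, and answer the question of Eilers and Ruiz.

\section{Row equivalence and isomorphism}\label{sec:rows}

In this section we turn equivalences of matrices into isomorphisms of algebras.

All graphs are countable. We identify vertices with their projections, and use the
convention $s_e^*s_e=r(e)$. A vertex $u$ \emph{reaches} $v$ if there is a path, possibly of
length zero, from $u$ to $v$. A \emph{component} is a maximal strongly connected subgraph
with at least one edge. It is \emph{finite} if it has finitely many edges, and
\emph{infinite} otherwise. A graph is \emph{regular} if it is row-finite and has no sinks.

Let $E$ be a regular graph with vertex set $V$ and adjacency matrix $A_E$. We write
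$\NN V\subseteq\ZZ V$ for the finitely supported row vectors, ordered coordinatewise, and
$1_K$ for the sum of a finite set $K$ of vertices. We say that $X\in\NN V$ reaches $v$ if
some vertex of $\supp X$ does. The \emph{row} of $v$ is $X_v:=\sum_{s(e)=v}r(e)$.

For $J\subseteq V$, a \emph{$J$-expansion} of $X\in\NN V$ is the result of finitely many
replacements of a summand $u\in J$ by $X_u$. Let $\sim_J$ be the equivalence relation that
this generates. We write $X\lesssim_J Y$ if $X+Z\sim_J Y$ for some $Z\in\NN V$, and
$X\preceq_J Y$ if $X\lesssim_J nY$ for some $n$. We omit $J$ when $J=V$, and write $\hat v$
for $V\setminus\{v\}$. Since $\NN V/{\sim_J}$ is the monoid of the graph in which the
vertices outside $J$ have been made sinks, \cite[Section~4 and Theorem~6.3]{AMP} gives the
following.
\begin{enumerate}
\item[(M1)] $X\sim_J Y$ if and only if $X$ and $Y$ have a common $J$-expansion. A
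$J$-expansion of $X+Y$ is a sum of $J$-expansions of $X$ and of $Y$.
\item[(M2)] If $Y\lesssim nZ$, then $Y\sim Y_1+\dots+Y_n$ with each $Y_i\lesssim Z$.
\item[(M3)] If $X+Z\sim_J Y+Z$, $Z\preceq_J X$ and $Z\preceq_J Y$, then $X\sim_J Y$.
\end{enumerate}
By (M1), $u\preceq Y$ if and only if some expansion of $u$ is supported on vertices that
$Y$ reaches. If $u$ lies on a cycle, this just means that $Y$ reaches $u$. Also, if
$H\subseteq V$ is hereditary, then $\sim$ and $\sim_H$ agree on $\NN H$.

A \emph{class} is an equivalence class $\kappa$ for the preorder $\preceq$ on $V$. We write
$\kappa^-$ for the hereditary set of vertices strictly below $\kappa$. A class contains at
most one component $\Gamma$. If it contains one, then every vertex of $\kappa$ reaches
$\Gamma$ and has an expansion supported in $\Gamma\cup\kappa^-$, and every edge leaving
$\Gamma$ ends in $\kappa^-$. If $\Gamma$ is not a cycle, then each $u\in\Gamma$ has two
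first-return paths, so $2u\lesssim_{\hat u}X_u$.

\begin{dfn}\label{dfn:row}
Let $E$ and $E'$ be regular graphs on the same vertex set $V$ that determine the same
relation $\sim$. A \emph{row equivalence} from $E$ to $E'$ is an invertible $V\times V$
integer matrix $U$ such that
\[
A_{E'}-I=U(A_E-I),
\]
and such that $U$ and $U^{-1}$ are row-finite and vanish at $(v,u)$ unless $u\preceq v$.
It is \emph{oriented} if each class $\kappa$ is of one of the following types.
\begin{enumerate}[(I)]
\item $\kappa$ contains an infinite component of each graph.
\item $\kappa$ contains no cycle of either graph. We then put $S_\kappa:=\emptyset$.
\item $\kappa$ contains a finite component of each graph, and both lie in a finite set
$S_\kappa\subseteq\kappa$ such that $S_\kappa\cup\kappa^-$ is hereditary in both graphs and
the $S_\kappa\times S_\kappa$ block of $U$ has determinant~$1$.
\end{enumerate}
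\end{dfn}

\begin{thm}\label{thm:lift}
If there is an oriented row equivalence from $E$ to $E'$, then there is a
$^*$-isomorphism $L_\ZZ(E)\cong L_\ZZ(E')$ that fixes every vertex.
\end{thm}

We will make the two graphs agree on larger and larger finite sets of rows, modifying each
graph in turn. Our moves are a form of the row operations of
\cite{Franks,Boyle,Sorensen,ERRS}, and the use of one very positive row to keep the others
positive comes from the first two of these papers. No determinant condition is needed in an
infinite component, because any discrepancy can be passed on to rows not yet treated.

Let $C$ be the free abelian group with basis $(\rho_v)_{v\in V}$, and define
$\partial:C\to\ZZ V$ by $\partial\rho_v=X_v-v$. A row equivalence provides a second basis
$\rho'_v:=\sum_uU(v,u)\rho_u$ with $\partial\rho'_v=X'_v-v$, where $X'_v$ is the row of $v$
in $E'$. We call a combination of the $\rho_h$ with $h\in\kappa^-$ a \emph{lower term}. We
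often use the following observation.
\begin{enumerate}
\item[($*$)] Suppose that $D\subseteq\kappa$ contains no cycle of $E$ and that
$(\kappa\setminus D)\cup\kappa^-$ is hereditary in $E$. If $c$ is a combination of the
$\rho_u$ with $u\in\kappa\cup\kappa^-$, and $\partial c$ vanishes on $D$, then $c$ involves
no $\rho_u$ with $u\in D$.
\end{enumerate}
Indeed, otherwise $\partial c$ is nonzero at any vertex of $D$ that occurs in $c$ and is
reached by no other such vertex. In particular, in type (III) the rows of $U$ and $U^{-1}$
indexed by $S_\kappa$ are supported in $S_\kappa\cup\kappa^-$. So the inverse of an
oriented row equivalence is oriented.

\begin{lem}\label{lem:types}
Suppose that there is a row equivalence from $E$ to $E'$. Then a class contains no cycle,
exactly one cycle, or more than one cycle of $E$ if and only if the same holds for $E'$.
\end{lem}
\begin{proof}
Let $M_\kappa$ be the quotient of $\NN(\kappa\cup\kappa^-)/{\sim}$ obtained by setting
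$\kappa^-$ equal to zero. It is the same for both graphs. If $\kappa$ contains at most one
cycle, then $M_\kappa$ is the monoid of a graph in which no cycle has an exit, so it is a
direct limit of free commutative monoids and is cancellative. If $\kappa$ contains more
than one cycle, then a vertex $u$ on a cycle is nonzero in $M_\kappa$ and satisfies
$2u\lesssim u$, so $M_\kappa$ is not cancellative. The first two cases are distinguished by
the kernel of the $\kappa\times\kappa$ block of $A_E-I$. This kernel is zero in the first
case by ($*$), and contains the sum of the vertices of the cycle in the second.
\end{proof}

A \emph{move at $v$} replaces the row $X_v$ by some $\tilde X\sim_{\hat v}X_v$. It also
replaces $\rho_v$ by $\rho_v+d$, where $d$ is any combination of the $\rho_u$ with
$u\preceq v$ and $u\ne v$ such that $\partial d=\tilde X-X_v$. Such a $d$ exists by (M1).
Moves are reversible and do not change $\sim$. After a move the two bases are still related
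by a row equivalence, and its diagonal blocks at classes not containing $v$ are unchanged.
By (M1), if $\tilde X\sim X_v$ and neither side reaches $v$, then
$\tilde X\sim_{\hat v}X_v$.

\begin{lem}\label{lem:move}
If $\tilde E$ is obtained from $E$ by a move at $v$, then there is a $^*$-isomorphism
$L_\ZZ(\tilde E)\cong L_\ZZ(E)$ that fixes all vertices and all edges not emitted by $v$.
\end{lem}
\begin{proof}
For $X=v_1+\dots+v_n$, put $p_X:=\operatorname{diag}(v_1,\dots,v_n)$. A \emph{unitary from
$X$ to $Y$} is a matrix $g=p_Ygp_X$ with $g^*g=p_X$ and $gg^*=p_Y$. Let $\theta_u$ be the
column $(s_e^*)_{s(e)=u}$. The Cuntz--Krieger relations at $u$ say exactly that $\theta_u$
is a unitary from $u$ to $X_u$. As $X_v\sim_{\hat v}\tilde X$, there is a unitary $g$ from
$X_v$ to $\tilde X$ that is a product of permutations and of matrices $\theta_u\oplus p_Z$
with $u\neq v$ and their adjoints. This product makes sense over both algebras. So
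$\tilde\theta_v\mapsto g\theta_v$ and $\theta_v\mapsto g^*\tilde\theta_v$ define mutually
inverse $^*$-homomorphisms fixing the other generators.
\end{proof}

We call $z\in\kappa$ a \emph{buffer} if $X_z\ge2z$. If $Z$ is the part of $X_z$ supported
in $\kappa^-$, we then put
\[
H(z):=\{h\in V:h\preceq Z\}\subseteq\kappa^-\qquad\text{and}\qquad
K(z):=\supp X_z\cup H(z).
\]

\begin{lem}\label{lem:buffer}
Let $z$ be a vertex of a class $\kappa$.
\begin{enumerate}
\item\label{it:make} Let $u\ne z$ lie in the same component as $z$, and let $Y\in\NN V$.
If $2u\lesssim_{\hat z}u$ and $Y\preceq_{\hat z}u$, then there is a move at $z$ whose new
row is at least $X_z+2z+Y$.
\item\label{it:one} Suppose that $z$ is a buffer and $t\in\kappa\setminus\{z\}$. Let $d$ be
a combination of the $\rho_u$ with $u\in K(z)\setminus\{t\}$ such that
$\tilde X:=X_t+\partial d\in\NN V$. If $t$ reaches $z$ once its row is replaced by
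$\tilde X$, then adding $d$ to $\rho_t$ is a move.
\item\label{it:SL} Suppose that $z$ is a buffer, and that $T\subseteq\kappa\setminus\{z\}$
is a finite set which, together with its out-neighbours, lies in $K(z)$. Let
$Q\in SL_T(\ZZ)$. Then moves at vertices of $T$ replace each $\rho_t$, $t\in T$, by an
element congruent to $\sum_uQ(t,u)\rho_u$ modulo $\rho_z$ and the $\rho_h$ with
$h\in H(z)$, in such a way that each $t\in T$ has an edge to $z$.
\end{enumerate}
\end{lem}
\begin{proof}
(\ref{it:make}) A shortest path from $u$ to $z$ gives $z\lesssim_{\hat z}u$. Since
$nu\lesssim_{\hat z}u$ for all $n$, we have $u\sim_{\hat z}u+2z+Y+Y'$ for some $Y'$. A
shortest path from $z$ to $u$ gives $u\lesssim_{\hat z}X_z$, so
$X_z\sim_{\hat z}X_z+2z+Y+Y'$.

(\ref{it:one}) Write $d=\sum d_u\rho_u$ and $Y=\sum|d_u|u$. Then
$X_t+Y\sim_{\hat t}\tilde X+Y$. Each $u\in K(z)$ satisfies $u\preceq_{\hat t}z$. Shortest
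paths from $t$ to $z$, before and after the change, give $z\lesssim_{\hat t}X_t$ and
$z\lesssim_{\hat t}\tilde X$. Now apply (M3).

(\ref{it:SL}) The vector $\partial\rho_z$ is nonnegative and has the same support as $X_z$.
For $h\in H(z)$ we have $nZ\sim_{H(z)}h+Y$ for some $n$ and some $Y\in\NN H(z)$. So any
element of $\ZZ K(z)$ can be turned into an element of $z+\NN K(z)$ by adding a combination
of $\partial\rho_z$ and the $\partial\rho_h$ with $h\in H(z)$. By (\ref{it:one}) we can
therefore first give each $t\in T$ an edge to $z$, and then perform any operation
$\rho_t\mapsto\rho_t\pm\rho_{t'}$, with $t\neq t'$ in $T$, modulo the stated elements. At
each step the rows of $T$ stay in $z+\NN K(z)$. These operations generate $SL_T(\ZZ)$.
\end{proof}

In the next three lemmas we fix an oriented row equivalence and a finite set $W$ that is
\emph{frozen}, meaning that $\rho_w=\rho'_w$ for all $w\in W$.

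\begin{lem}\label{lem:infinite}
Let $\kappa$ be of type \textup{(I)} and let $v\in\kappa\setminus W$. Then moves of $E$ at
vertices of $\kappa\setminus W$ make $W\cup\{v\}$ frozen, and leave $\kappa$ of type
\textup{(I)}.
\end{lem}
\begin{proof}
Write $\rho'_v=\sum c_u\rho_u$. Choose a finite $T\subseteq\kappa\setminus W$ with
$|T|\ge2$ that contains $v$, every $u\in\kappa\setminus W$ with $c_u\ne0$, and every vertex
of $\kappa\setminus W$ that receives an edge of $E'$ from $W\cup\{v\}$. Modulo lower terms,
$(\rho_u)_{u\in\kappa}$ and $(\rho'_u)_{u\in\kappa}$ are bases of the same group, and they
agree on $W\cap\kappa$. So the integers $(c_t)_{t\in T}$ are coprime. As $|T|\ge2$, they
form row $v$ of some $Q\in SL_T(\ZZ)$.

Let $K$ be the finite set consisting of $T$, its out-neighbours in $E$, and the $u$ with
$c_u\neq0$. Fix a vertex $u_0$ of the component $\Gamma$ of $E$ in $\kappa$. The relations
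$2u_0\lesssim u_0$ and $1_K\preceq u_0$ can be derived using the rows of a finite set $J$.
Since $\Gamma$ is infinite, we can choose $z\in\Gamma$ outside $J\cup K\cup W\cup\{u_0\}$.
By Lemma~\ref{lem:buffer}(\ref{it:make}), a move makes $z$ a buffer that keeps its old
edges and has an edge to each vertex of $K$. Apply Lemma~\ref{lem:buffer}(\ref{it:SL}) to
$Q$. Afterwards $\rho'_v-\rho_v$ is a combination of the $\rho_u$ with
$u\in K(z)\setminus T$.

In $E'$ the vertex $v$ reaches an infinite component, so some path of $E'$ within $\kappa$
leads from $v$ out of $W\cup\{v\}$. Its first vertex outside this set lies in
$T\setminus\{v\}$, and so has an edge to $z$ in our current graph. Hence $v$ still reaches
$z$ when its row is replaced by $X'_v$. By Lemma~\ref{lem:buffer}(\ref{it:one}), replacing
$\rho_v$ by $\rho'_v$ is a move.

In the resulting graph every vertex of $T$ reaches $z$, and $z$ has edges to all former
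out-neighbours of $T\cup\{z\}$. So the vertices of $\Gamma$ still lie in one component.
\end{proof}

\begin{lem}\label{lem:acyclic}
Let $\kappa$ be of type \textup{(II)} or \textup{(III)} with $S_\kappa\subseteq W$, and let
$v\in\kappa\setminus W$. Then moves of $E$ at vertices of $\kappa\setminus W$ make
$W\cup\{v\}$ frozen, and preserve the type of $\kappa$.
\end{lem}
\begin{proof}
The set $D:=\kappa\setminus S_\kappa$ contains no cycle of either graph. Expand $X'_v$
using the common rows of $W\cap D$ until no vertex of $W\cap D$ remains, and call the
result $Y$. This process terminates, and $v\notin\supp Y$, because $D$ contains no cycle of
$E'$. We have $Y\sim v\sim X_v$.

By (M1), $Y$ and $X_v$ have a common expansion in $E$. It does not reach $v$, because $v$
is not on a cycle. Suppose that some $t\in\supp Y$ reaches $v$ in $E$. Then
$t\in D\setminus(W\cup\{v\})$, and by (M1) some expansion of $X_t$ does not reach $v$.
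Making this expansion the row of $t$ is a move, since $t$ is not on a cycle, and it does
not enlarge the set of vertices that any vertex reaches. After finitely many such moves,
$Y$ does not reach $v$. Hence $X'_v$ does not reach $v$ either.

So $X'_v\sim_{\hat v}X_v$, and there is a move at $v$ with
$\partial(\rho_v+d)=\partial\rho'_v$. By ($*$), $\rho'_v-\rho_v-d$ does not involve
$\rho_v$. So replacing $\rho_v$ by $\rho'_v$ is a move, and it creates no cycle.
\end{proof}

\begin{lem}\label{lem:finite}
Let $\kappa$ be of type \textup{(III)} with $S_\kappa\cap W=\emptyset$. Let $\tilde E$ have
the rows of $E'$ on $S_\kappa$ and those of $E$ elsewhere. Then $\tilde E$ determines the
same relation $\sim$ as $E$, and there is a $^*$-isomorphism $L_\ZZ(\tilde E)\cong L_\ZZ(E)$
fixing all vertices and all edges not emitted by $S_\kappa$.
\end{lem}
\begin{proof}
Put $S:=S_\kappa$. Both $\kappa^-$ and $S\cup\kappa^-$ are hereditary in $E$ and $E'$. So
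on each of these sets the rows of either graph generate the restriction of $\sim$, and the
first assertion follows. Give $\tilde E$ the basis consisting of $\rho'_s$ for $s\in S$ and
$\rho_u$ for $u\notin S$.

It suffices to show that after adjoining the same finitely many sources to $E$ and
$\tilde E$, and adding them to $S$, we can make the two graphs equal by moves at vertices
of $S$. For then Lemma~\ref{lem:move} gives an isomorphism, which restricts to the corners
spanned by the original vertices. We may thus assume that $V=S\cup\kappa^-$ and
$E'=\tilde E$. Neither moves nor adjoining sources alter the determinant of the
$S\times S$ block of $U$. Let $\Gamma$ and $\Gamma'$ be the two components in $S$. If $Z_0$
is the sum of the ranges of the edges leaving $\Gamma$, then $h\preceq Z_0$ for all
$h\in\kappa^-$, and likewise for $\Gamma'$. By Lemma~\ref{lem:types} there are two cases.

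\textbf{Case 1:} neither component is a cycle. Choose $a\in\Gamma$ and $a'\in\Gamma'$, and
adjoin sources $z$ and $z'$ with rows $a$ and $a'$. In $E$ we have
$X_a\sim_{\hat a}2a+Y$ for some $Y$. So we can move the row of $a$ to $a+z+Y$, and then the
row of $z$ to $a+2z+2Y$. Now $2z\lesssim_{\hat a}z$. Since
$\supp X_a\subseteq\supp X_z$, every vertex $u$ satisfies $u\preceq_{\hat a}z$. By
Lemma~\ref{lem:buffer}(\ref{it:make}), we can make $a$ a buffer with
$\partial\rho_a\ge2\cdot1_S+Z_0$, so that $K(a)=V$. Treat $a'$ in $E'$ in the same way, and
write $\beta:=\rho_a$ and $\beta':=\rho'_{a'}$ for the resulting basis elements.

Adjoin one more source $w$ with row $a$ and basis element $\omega$, and put
$\sigma:=\beta+\beta'-\omega$. Then $w+\partial\sigma$ is a nonnegative vector, and any
graph having it as the row of $w$ has $w$ as a buffer with $K(w)=V$. In $E$, replacing
$\beta$ by $\beta-\omega$ is a move, after which $a$ is a buffer with $K(a)=V$. Modulo
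$\beta-\omega$ and lower terms, $C$ is identified with the corresponding quotient before
$w$ was adjoined, and $\sigma$ is congruent to the primitive element $\beta'$. So the
coordinates of $\sigma$ at the vertices of $S\setminus\{a\}$ are coprime. By parts
(\ref{it:SL}) and (\ref{it:one}) of Lemma~\ref{lem:buffer}, we can arrange that
$\rho_w=\sigma$. Symmetrically, we can arrange that $\rho'_w=\sigma$.

Modulo $\sigma$ and lower terms, the two bases now differ by an element of
$SL_{S\setminus\{w\}}(\ZZ)$. Apply Lemma~\ref{lem:buffer}(\ref{it:SL}) with buffer $w$ to
both graphs, so that $\rho_s$ and $\rho'_s$ become congruent and every $s\in S$ has an edge
to $w$ in each graph. By Lemma~\ref{lem:buffer}(\ref{it:one}) we can then replace each
$\rho_s$ by $\rho'_s$.

\textbf{Case 2:} both components are cycles. Say that a graph is \emph{based at} $u\in S$
if its only cycle in $S$ is a loop at $u$. Then $X_u=u+Z$ with $Z\in\NN\kappa^-$, and
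$h\preceq Z$ for all $h\in\kappa^-$. Expanding a row around the cycle, we can base $E$ at
some $u$ and $E'$ at some $u'$. We claim that $E$ can also be based at $u'$.

Suppose that $u\ne u'$. Each of $u$ and $u'$ generates $M_\kappa\cong\NN$, so $u'\sim u+Y$
with $Y\in\NN\kappa^-$. By (M2), $Y\sim Y_1+\dots+Y_n$ with $n\geq1$ and $Y_j\lesssim Z$.
Put $u_0:=u$ and $u_n:=u'$, and for $0<j<n$ adjoin a source $u_j$ with row
$u+Y_1+\dots+Y_j$. Suppose that $E$ is based at $u_{j-1}$, with row $u_{j-1}+Z_j$ for some
$Z_j\sim Z$, and write $Z\sim Y_j+Z_j'$. The following replacements of rows are successive
moves:
\[
X_{u_j}:=u_{j-1}+Y_j,\qquad X_{u_{j-1}}:=u_j+Z_j',\qquad X_{u_j}:=u_j+Z_j'+Y_j .
\]
They base $E$ at $u_j$, and the claim follows by induction.

So assume that both graphs are based at $u$, with $X_u=u+Z$ and $X'_u=u+Z'$. For
$s\in S\setminus\{u\}$, expand $X'_s$ until it is supported in $\{u\}\cup\kappa^-$, and
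then move $X_s$ to $X'_s$. By ($*$), modulo lower terms $\rho'_u$ and each $\rho'_s-\rho_s$
are multiples of $\rho_u$. Since the determinant is $1$, it follows that $\rho'_u-\rho_u$
is a lower term. So $Z+Y\sim Z'+Y$ for some $Y\in\NN\kappa^-$, and (M3) gives
$Z\sim_{\kappa^-}Z'$. A last move at $u$ makes the graphs equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Call a finite set \emph{complete} if it contains $S_\kappa$ whenever it meets a class
$\kappa$ of type (III). Suppose that $W\subseteq W'$ are complete and that $W$ is frozen.
Apply Lemma~\ref{lem:finite} to the sets $S_\kappa\subseteq W'\setminus W$, replacing
$\rho_s$ by $\rho'_s$ for $s\in S_\kappa$. Then apply Lemmas~\ref{lem:infinite}
and~\ref{lem:acyclic} to the other vertices of $W'\setminus W$ in turn. This modifies $E$
so that $W'$ is frozen and the row equivalence is still oriented, with the same sets
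$S_\kappa$. It also gives a $^*$-isomorphism between the old and new algebras that fixes
all vertices and all edges emitted by $W$. By symmetry we may modify $E'$ instead.

Enumerate $V$, $E^1$ and $(E')^1$. We construct graphs $E_n$ and $E'_n$, increasing
complete frozen sets $W_n$, and vertex-fixing $^*$-isomorphisms
\[
\alpha_n:L_\ZZ(E_n)\to L_\ZZ(E)\qquad\text{and}\qquad\alpha'_n:L_\ZZ(E'_n)\to L_\ZZ(E'),
\]
starting from $E$, $E'$, the empty set and the identity maps. For odd $n$, choose a
complete $W_n\supseteq W_{n-1}$ containing the first $n$ vertices, and so large that the
preimages under $\alpha_{n-1}$ of the first $n$ edges of $E$ lie in the $^*$-subring
generated by $V$ and the edges emitted by $W_n$. Keep $E_{n-1}$ and $\alpha_{n-1}$, modify
$E'_{n-1}$ so as to freeze $W_n$, and compose $\alpha'_{n-1}$ with the resulting
isomorphism. For even $n$, exchange the roles of the two graphs.

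Identify the edges emitted by a vertex in the two graphs at the stage when it is frozen.
Let $D_n$ be the graph with vertex set $V$ and the edges emitted by $W_n$, and let
$D:=\bigcup_nD_n$. Then $L_\ZZ(D)=\varinjlim L_\ZZ(D_n)$, and
$L_\ZZ(D_n)\to L_\ZZ(E_n)$ is injective by the graded uniqueness theorem \cite{Tomforde}.
For $m\ge n$, the maps $\alpha_m$ and $\alpha_n$ agree on $L_\ZZ(D_n)$. So they define an
injective $^*$-homomorphism $L_\ZZ(D)\to L_\ZZ(E)$, which is surjective by our choices at
odd stages. Likewise $L_\ZZ(D)\cong L_\ZZ(E')$.
\end{proof}

\section{Indices and signs}\label{sec:index}

We now go in the opposite direction. A \emph{source extension} of a regular graph is a
regular graph obtained by adjoining countably many sources whose edges end in the original
graph.

\begin{thm}\label{thm:descend}
Let $E_0$ and $E_0'$ be regular graphs and let $k$ be a field. Suppose that one of the
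following holds:
\begin{enumerate}[\upshape(a)]
\item $C^*(E_0)\otimes\Kk\cong C^*(E_0')\otimes\Kk$, and neither graph has a finite
component;
\item $L_k(E_0)$ and $L_k(E_0')$ are Morita equivalent rings, and every finite component
of $E_0$ is a cycle; or
\item the groupoids $G_{E_0}$ and $G_{E_0'}$ are equivalent.
\end{enumerate}
Then $E_0$ and $E_0'$ have source extensions related by an oriented row equivalence.
\end{thm}

We first put the two graphs on one vertex set. Let $B(\cdot)$ denote $C^*(\cdot)$ in case
(a) and $L_k(\cdot)$ in the other cases. By \cite[Theorems~3.5 and~7.1]{AMP}, the map
$X\mapsto[p_X]$ identifies the graph monoid with the monoid of equivalence classes of
projections, or idempotents, over $B(\cdot)$. Identify the categories of projections, or of
finitely generated projective modules, over the two algebras using the given equivalence.
Each vertex $w$ of $E_0'$ is then isomorphic to $p_X$ for some sum $X$ of vertices of
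$E_0$. Adjoin $w$ to $E_0$ as a source with row $X$, and call the resulting graph $E$.
Define $E'$ symmetrically. Both graphs have vertex set $V:=E_0^0\sqcup(E_0')^0$.

Each of $B(E)$ and $B(E')$ is the algebra of finitely supported matrices of morphisms
between the objects $v\in V$, completed in case (a). So we may identify them with a single
algebra $B$, with the same vertices in both descriptions. In particular $E$ and $E'$
determine the same relation $\sim$.

In case (c) we make these choices in the groupoid
$G_{E_0}\times\Rr\cong G_{E_0'}\times\Rr$ provided by \cite[Theorem~2.1]{CRS}, where
$\Rr=\NN\times\NN$. We do so by partitioning the cylinder set of each vertex of one graph
into cylinder sets of the other. Then the identification comes from an isomorphism
$G_E\cong G_{E'}$ that preserves each cylinder set $Z(v)$.

In all cases we may expand the rows of the new sources as far as we like. So we can assume
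that whenever a class $\kappa$ contains finite components $\Gamma$ of $E$ and $\Gamma'$ of
$E'$, and $S_\kappa$ is the union of their vertex sets, the set $S_\kappa\cup\kappa^-$ is
hereditary in both graphs.

The identification need not be $k$-linear, and the next lemma makes up for this.

\begin{lem}\label{lem:scalars}
In cases \textup{(b)} and \textup{(c)}, every scalar multiple $\lambda v$ of a vertex in
$L_k(E')$ lies in the diagonal of $L_k(E)$, and vice versa.
\end{lem}
\begin{proof}
These multiples form a subfield of the centre of $vBv$. Regard $L_k(E)$ as the Steinberg
algebra of $G_E$. A function that commutes with the diagonal is supported on the isotropy.
On such functions, restriction to the isotropy group at $x\in Z(v)$ is a ring homomorphism
into $k$ or $k[t,t^{-1}]$. Every unital subfield of $k[t,t^{-1}]$ lies in $k$, because the
units are monomials. So $\lambda v$ is supported on the unit space.
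\end{proof}

Let $\Tt(E)$ be the Toeplitz algebra of $E$ in case (a), and its Cohn path algebra
otherwise. It acts on the space with basis the finite paths, preserving for each $u$ the
subspace $\mathcal F_u$ spanned by the paths that end at $u$. The kernel of $\Tt(E)\to B$
is the direct sum over $u$ of the compact operators, respectively the finitely supported
matrices, on $\mathcal F_u$. The inclusion of the span of the vertices in $\Tt(E)$ induces
isomorphisms on $K_0$ and $K_1$. In case (a) this is \cite[Theorem~4.4]{Pimsner}.
Otherwise it follows from \cite[Theorem~7.6]{ABC}, since $\Tt(E)$ is the Leavitt path
algebra of $E$ with a sink added for each vertex \cite[Section~1.5]{AAS}.

An \emph{isomorphism from $X$ to $Y$} is a matrix $g=p_Ygp_X$ over $B$ that has an inverse
$p_Xg^{-1}p_Y$. A lift of $g$ to $\Tt(E)$ gives a Fredholm operator at each $u$, which is
invertible for all but finitely many $u$. Let $\ind_E(g)\in\ZZ V$ be the vector of indices.
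It is additive under composition and direct sums, it vanishes on permutations, and it is
supported on $\{u:u\preceq X\}$. On automorphisms it is the boundary map on $K_1(B)$; see
\cite{CET} for a closely related description. The column $\theta_v$ deletes the first edge
of a path, so $\ind_E(\theta_v)=v$. Write $\theta'_v$ for the corresponding columns of
$E'$, and let $U$ be the matrix whose row $v$ is $\ind_E(\theta'_v)$.

\begin{lem}\label{lem:index}
We have $\ind_E(g)=\ind_{E'}(g)U$ for every isomorphism $g$, and $U$ is a row equivalence
from $E$ to $E'$.
\end{lem}
\begin{proof}
Let $g$ be an isomorphism from $X$ to $Y$. The image of its index in
$K_0(\Tt(E))=\ZZ V$ is $X-Y$, and the rank-one idempotent $v-\sum_{s(e)=v}s_es_e^*$ has
class $v-X_v$. Hence
\begin{equation}\label{eq:boundary}
\ind_E(g)(A_E-I)=Y-X,
\end{equation}
and similarly for $E'$.

Suppose first that $X=Y$ and $\ind_{E'}(g)=0$. By exactness, the class of $g$ in $K_1(B)$
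comes from $K_1(\Tt(E'))$. In case (a) it is therefore zero. Otherwise it is a sum of
classes of scalar multiples of vertices in $L_k(E')$. By Lemma~\ref{lem:scalars} these lift
to operators that are diagonal with respect to the paths of $E$, so they have index zero.
Either way, $\ind_E(g)=0$.

In general, write $\ind_{E'}(g)=d^+-d^-$ with $d^\pm\in\NN V$, and let $h^\pm$ be the direct
sum of $d^\pm_v$ copies of $\theta'_v$ over all $v$. By \eqref{eq:boundary} for $E'$, the
matrix $g\oplus h^-\oplus(h^+)^{-1}$ is, up to a permutation, an automorphism. Its index
for $E'$ is zero, and hence so is its index for $E$. This says that
$\ind_E(g)=(d^+-d^-)U$.

Taking $g=\theta_v$, and using symmetry, we see that the matrix with rows
$\ind_{E'}(\theta_v)$ is inverse to $U$. Both matrices have the required support, and
\eqref{eq:boundary} with $g=\theta'_v$ gives $U(A_E-I)=A_{E'}-I$.
\end{proof}

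It remains to examine the finite components.

\begin{lem}\label{lem:finiteness}
In cases \textup{(b)} and \textup{(c)}, a class contains a finite component of $E$ if and
only if it contains a finite component of $E'$.
\end{lem}
\begin{proof}
By symmetry and Lemma~\ref{lem:types}, it suffices to rule out a class $\kappa$ containing
a finite component $\Gamma$ of $E$ and an infinite component $\Gamma'$ of $E'$. The edges
of $\Gamma$ and their adjoints can be written using finitely many edges of $E'$. Choose an
edge $f$ of $\Gamma'$ not among these, and grade $B=L_k(E')$ by giving $f$ degree $1$ and
all other edges degree $0$. Let $\bar B$ be the quotient by the ideal generated by
$\kappa^-$, and fix $u\in\Gamma$.

The corner $u\bar Bu$ is spanned, as a subspace of a quotient of $L_k(E)$, by products of
edges of $\Gamma$ and their adjoints. By Lemma~\ref{lem:scalars} it lies in degree $0$. But
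it contains the nonzero element $s_\mu s_\gamma s_\mu^*$ of positive degree, where $\gamma$
is a closed path of $E'$ through $f$ and $\mu$ is a path of $E'$ from $u$ to $s(\gamma)$.
\end{proof}

Now fix a class $\kappa$ containing finite components $\Gamma$ and $\Gamma'$. Put
$S:=S_\kappa$, and let $U_S$ be the $S\times S$ block of $U$. Let $B_1$ be the corner of
$B$ spanned by $S\cup\kappa^-$, and let $N$ be its ideal generated by $\kappa^-$. Then
$B_1/N$ is the Leavitt path algebra of both of the finite regular graphs $E|_S$ and
$E'|_S$. A path from $S\cup\kappa^-$ that ends in $S$ lies in $S$, so $U_S$ is the matrix
that Lemma~\ref{lem:index} associates to this pair.

\begin{lem}\label{lem:cycle}
In cases \textup{(b)} and \textup{(c)}, if $\Gamma$ and $\Gamma'$ are cycles and
$\kappa^-\ne\emptyset$, then $\det U_S=1$.
\end{lem}
\begin{proof}
Let $\gamma,\gamma'\in\ZZ S$ be the sums of the vertices of the two cycles, and let $f$ be
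the column listing the images of the vertices of $S$ in $M_\kappa=\NN$. Then $\gamma$ and
$f$ span the left and right kernels of $I-A_{E|_S}$. The diagonal cofactor of this matrix
at a vertex of $\Gamma$ is $1$, so $\adj(I-A_{E|_S})=f\gamma$. Likewise
$\adj(I-A_{E'|_S})=f\gamma'$. Taking adjugates in $I-A_{E'|_S}=U_S(I-A_{E|_S})$ gives
$\gamma'U_S=\det(U_S)\gamma$.

Let $x\in uBu$ and $y\in u'Bu'$ be the elements given by the cycles $\Gamma$ and $\Gamma'$,
based at $u$ and $u'$. As $u$ and $u'$ are equal in $M_\kappa$, there are $a\in uBu'$ and
$b\in u'Bu$ with $ab\equiv u$ and $ba\equiv u'$ modulo $N$. We have
$u(B_1/N)u=k[x,x^{-1}]$, so $ay^*b\equiv\lambda x^{-m}$ for some $\lambda\in k^\times$ and
$m\in\ZZ$. With respect to $E|_S$, the indices of $x^*$ and $y^*$ are $\gamma$ and
$\gamma'U_S$. So $m=\det U_S$.

Suppose that $m=-1$. Then $y^*b-\lambda bx\in N$. The ideal $N$ is spanned by elements
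$s_\alpha s_\beta^*$ with $r(\beta)\in\kappa^-$, in either graph. So each $c\in N$
satisfies $cx^n=0$ and $(y^*)^nc=0$ for all large $n$. Choose a path $\mu$ of $E$ from $u$
into $\kappa^-$, and put $c_n:=bx^ns_\mu\in N$. For all large $n$ we have
$y^*c_n=\lambda c_{n+1}$ and $ac_n=x^ns_\mu\ne0$. So for large $n$ no power of $y^*$
annihilates $c_n$, a contradiction.
\end{proof}

The next argument adapts the proof by Parry and Sullivan \cite{ParrySullivan} that
$\det(I-A)$ is a flow invariant, and its use in \cite{MatsumotoMatui}. We need it also when
that determinant is zero.

\begin{lem}\label{lem:sign}
In case \textup{(c)}, if $\Gamma$ and $\Gamma'$ are not cycles, then $\det U_S=1$.
\end{lem}
\begin{proof}
The infinite paths in $S$ are the points of $\bigcup_{s\in S}Z(s)$ whose orbits miss
$Z(h)$ for all $h\in\kappa^-$. So $E|_S$ and $E'|_S$ have the same groupoid $G$. Its unit
space has no isolated points.

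By a \emph{presentation} of $G$ we mean a finite regular graph $D$, compact open sets
$O_v\subseteq G^{(0)}$, and compact open bisections $b_e$, with the following properties.
The source of $b_e$ is $O_{r(e)}$; the ranges of the $b_e$ with $s(e)=v$ partition $O_v$;
and these data identify $G_D$ with the pullback of $G$ to $\bigsqcup_vO_v$. Two
presentations with the same vertices and sets $O_v$ have a matrix $U(D,D')$ as in
Lemma~\ref{lem:index}, and that lemma shows that its determinant is multiplicative in the
pair.

\textbf{Claim.} If a continuous cocycle $c:G\to\ZZ$ is constant on the bisection of every
edge of $D$ and $D'$, and positive on every cycle of $D$ and $D'$, then $\det U(D,D')=1$.

Let $A_D(t)$ be the adjacency matrix in which an edge $e$ has weight $t^{c(e)}$. Expanding
the determinant over disjoint cycles shows that $\det(I-A_D(t))\in1+t\ZZ[t]$, and similarly
for $D'$. Suppose that $P$ is a finite set of paths of $D$ whose cylinder sets partition
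$Z(v)$. Let $\ell(P)$ be the sum of $t^{c(\nu)}r(\nu)$ over the distinct proper prefixes
$\nu$ of members of $P$. Telescoping gives
\[
\sum_{\mu\in P}t^{c(\mu)}r(\mu)-v=\ell(P)(A_D(t)-I).
\]
By compactness there are such a set $P$ at $v$, such a set $P_f$ at $r(f)$ for each edge
$f$ of $D'$ emitted by $v$, and a bijection $\mu\leftrightarrow(f,\nu)$ between $P$ and
$\bigsqcup_fP_f$, such that $r(\mu)=r(\nu)$ and $b_\mu=b'_fb_\nu$. Then
$c(\mu)=c(f)+c(\nu)$. Let $U(t)$ be the matrix whose row $v$ is
$\ell(P)-\sum_ft^{c(f)}\ell(P_f)$. We obtain $U(t)(A_D(t)-I)=A_{D'}(t)-I$, and additivity
of the index gives $U(1)=U(D,D')$. By symmetry, $\det(I-A_D(t))$ and $\det(I-A_{D'}(t))$
divide each other in $\ZZ[t,t^{-1}]$. Both lie in $1+t\ZZ[t]$, so they are equal. Hence
$\det U(t)=1$, proving the claim.

Let $c$ and $c'$ be the canonical cocycles of $E|_S$ and $E'|_S$. Each cycle of $E|_S$
determines a nontrivial isotropy element that contracts a neighbourhood of its base point
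to that point. If $c'$ were zero on this element, it would be a unit. If $c'$ were
negative, its inverse would be contracting too, and the point would be isolated. So $c'$ is
positive on the cycles of $E|_S$.

Fix $n$. We define three presentations whose vertices are the elements of $S$ and the paths
$\mu$ of length $n$ in $E|_S$, with the corresponding cylinder sets.
\begin{itemize}
\item $D_1$ is $E|_S$, with each $\mu$ adjoined as a source with row $r(\mu)$.
\item $D_2$ is the higher block graph of $E|_S$, in which $\mu_1\cdots\mu_n$ has an edge to
each $\mu_2\cdots\mu_ne$. Each $s\in S$ is adjoined as a source with an edge, given by the
identity bisection, to each $\mu$ with $s(\mu)=s$.
\item $D_3$ is $E'|_S$, with each $\mu$ adjoined as a source using a partition of $Z(\mu)$
into cylinder sets of $E'|_S$.
\end{itemize}
The claim applies to $(D_1,D_2)$ with the cocycle $c$. For large $n$ it applies to
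$(D_2,D_3)$ with the cocycle $c'$. So $\det U(D_1,D_3)=1$. This matrix is block triangular,
with diagonal blocks $U_S$ and an identity matrix.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:descend}]
Lemma~\ref{lem:index} provides a row equivalence $U$. In case (a), it is oriented by
Lemma~\ref{lem:types}. In cases (b) and (c), Lemmas~\ref{lem:types}
and~\ref{lem:finiteness} show that each class is of type (I) or (II), or contains a finite
component of each graph. Lemmas~\ref{lem:cycle} and~\ref{lem:sign} give the required
determinants, except where $\Gamma'$ is a cycle with no exit. There
$\partial\sum_{w\in\Gamma'}\rho'_w=0$. So if the determinant is $-1$, we can correct it by
subtracting $2\sum_{w\in\Gamma'}\rho'_w$ from one $\rho'_u$ with $u\in\Gamma'$. This
operation is an involution affecting only rows of $U$ in that class, so it can be performed
in all such classes at once.
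\end{proof}

\section{Consequences for graph algebras}\label{sec:consequences}

We now allow sinks and infinite emitters. Write $E^\sharp$ for a Drinen--Tomforde
desingularisation of $E$ \cite{DrinenTomforde}. This is a regular graph, and $G_E$ is
equivalent to $G_{E^\sharp}$ (see \cite[Lemma~4.3]{CRS} and the proof of
\cite[Theorem~4.2]{CRS}). The $C^*$-algebra and Leavitt path algebras of $E$ are the full
corners of those of $E^\sharp$ spanned by $E^0$. Desingularisation replaces the $j$th edge
of an infinite emitter by a path of length $j$. So it induces a bijection between
components that preserves both finiteness and being a cycle.

We use two published results. By \cite[Theorems~2.1 and~4.2]{CRS}, $G_E$ and $G_F$ are
equivalent if and only if $G_E\times\Rr\cong G_F\times\Rr$, if and only if there is a
diagonal-preserving isomorphism $C^*(E)\otimes\Kk\cong C^*(F)\otimes\Kk$. By
\cite[Theorem~1]{Carlsen}, $G_E\cong G_F$ if and only if $L_\ZZ(E)$ and $L_\ZZ(F)$ are
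$^*$-isomorphic.

\begin{thm}\label{thm:main}
Let $E$ and $F$ be countable graphs, let $k$ be a field, and let $R$ be a nonzero
commutative ring with~$1$. The following are equivalent:
\begin{enumerate}
\item\label{it:G} $G_E\times\Rr\cong G_F\times\Rr$;
\item\label{it:diag} there is a diagonal-preserving isomorphism
$C^*(E)\otimes\Kk\cong C^*(F)\otimes\Kk$;
\item\label{it:U} $E^\sharp$ and $F^\sharp$ have source extensions that are related by an
oriented row equivalence.
\end{enumerate}
If every finite component of $E$ is a cycle, then these are also equivalent to each of
\begin{enumerate}\setcounter{enumi}{3}
\item\label{it:R} $L_R(E)\otimes M_\infty(R)\cong L_R(F)\otimes M_\infty(R)$ as
$R$-algebras;
\item\label{it:k} $L_k(E)$ and $L_k(F)$ are Morita equivalent rings.
\end{enumerate}
If neither $E$ nor $F$ has a finite component, then \textup{(\ref{it:G})--(\ref{it:k})} are
equivalent to
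\begin{enumerate}\setcounter{enumi}{5}
\item\label{it:C} $C^*(E)\otimes\Kk\cong C^*(F)\otimes\Kk$.
\end{enumerate}
\end{thm}
\begin{proof}
We have just recalled that (\ref{it:G})${\iff}$(\ref{it:diag}), and
Theorem~\ref{thm:descend}(c) gives (\ref{it:G})${\implies}$(\ref{it:U}). If (\ref{it:U})
holds, then the two source extensions have isomorphic groupoids by Theorem~\ref{thm:lift}
and Carlsen's theorem. The groupoid of a regular graph is the reduction of the groupoid of
any source extension to a full clopen set. So (\ref{it:G}) follows from
\cite[Proposition~2.5]{CRS}.

Passing to Steinberg algebras and $C^*$-algebras shows that (\ref{it:G}) always implies
(\ref{it:R}), (\ref{it:k}) and (\ref{it:C}). Reducing (\ref{it:R}) modulo a maximal ideal
of $R$ gives (\ref{it:k}) for the residue field. Under the stated hypotheses, parts (b) and
(a) of Theorem~\ref{thm:descend} show that (\ref{it:k}) and (\ref{it:C}) each imply
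(\ref{it:U}).
\end{proof}

There is a corresponding statement without stabilisation.

\begin{cor}\label{cor:iso}
Let $E$ and $F$ be countable graphs. Suppose either that $C^*(E)\cong C^*(F)$ and neither
graph has a finite component, or that $L_k(E)\cong L_k(F)$ as rings for some field $k$ and
every finite component of $E$ is a cycle. Then $G_E\cong G_F$.
\end{cor}
\begin{proof}
Identify the two isomorphic algebras, and apply Theorems~\ref{thm:descend}
and~\ref{thm:lift} to $E^\sharp$ and $F^\sharp$. We obtain one Leavitt path algebra $L$
over $\ZZ$, with vertex set $V$, whose corners spanned by $E^0$ and $F^0$ are $L_\ZZ(E)$
and $L_\ZZ(F)$. Sums of vertices that are equivalent over the given algebra are related by
$\sim$, and so by a unitary over $L$.

Let $(p_n)$ and $(q_n)$ be increasing sequences of finite sums of vertices that exhaust
$E^0$ and $F^0$. Passing to subsequences, we can assume that
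$p_1\le q_1\le p_2\le q_2\le\cdots$ in the given algebra. For $C^*$-algebras this requires
the usual perturbation by unitaries close to $1$, which does not change the classes of the
differences $p_{n+1}-p_n$ and $q_{n+1}-q_n$. Let $Y_1,Y_2,\ldots\in\NN V$ represent
$p_1,\ q_1-p_1,\ p_2-q_1,\ldots$. With $q_0:=0$, we have
\[
p_1\sim Y_1,\qquad p_{n+1}-p_n\sim Y_{2n}+Y_{2n+1},\qquad q_n-q_{n-1}\sim Y_{2n-1}+Y_{2n}.
\]
So both corners are $^*$-isomorphic to the ring of finitely supported matrices $(g_{ij})$
over $L$ with $g_{ij}=p_{Y_i}g_{ij}p_{Y_j}$. Now apply Carlsen's theorem.
\end{proof}

Abrams and Tomforde \cite{AbramsTomforde} conjectured that graphs with isomorphic, or
Morita equivalent, complex Leavitt path algebras have isomorphic, respectively Morita
equivalent, $C^*$-algebras. Theorem~\ref{thm:main} and Corollary~\ref{cor:iso} prove both
conjectures for graphs whose finite components are cycles, and both converses for graphs
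with no finite component.

A graph whose $C^*$-algebra is purely infinite and simple has exactly one component. The
next result extends the stable classification of \cite{Sorensen,RuizTomforde} to graphs
with infinitely many vertices, and gives the classification up to isomorphism that was left
open in \cite{RuizTomforde}.

\begin{cor}\label{cor:KP}
Let $E$ and $F$ be countable graphs with infinite components whose $C^*$-algebras are
purely infinite and simple. Then the conditions of Theorem~\ref{thm:main} hold if and only
if $K_i(C^*(E))\cong K_i(C^*(F))$ for $i=0,1$. If $E^0$ and $F^0$ are finite and the
isomorphism of $K_0$-groups preserves the class of the unit, then $G_E\cong G_F$, and so
$L_R(E)\cong L_R(F)$ for every commutative ring $R$ with~$1$.
\end{cor}
\begin{proof}
Both $C^*$-algebras are Kirchberg algebras satisfying the UCT. By the Kirchberg--Phillips
theorem \cite{Phillips}, the hypotheses on $K$-theory make them stably isomorphic,
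respectively isomorphic. Apply Theorem~\ref{thm:main} and Corollary~\ref{cor:iso}.
\end{proof}

Let $E(\infty)$ be the graph with one vertex and infinitely many loops, and let
$E(\infty,-)$ be obtained from it by a Cuntz splice and the addition of one source, as in
\cite{EilersRuiz}. Both graphs have $C^*$-algebra $\Oo_\infty$, and Eilers and Ruiz ask
whether some isomorphism between them preserves the diagonal.

\begin{cor}\label{cor:ER}
We have $G_{E(\infty)}\cong G_{E(\infty,-)}$. In particular, there are diagonal-preserving
isomorphisms between the $C^*$-algebras of these graphs, and between their Leavitt path
algebras over any commutative ring with~$1$.
\end{cor}
\begin{proof}
Each graph has just one component, which is infinite. Apply Corollary~\ref{cor:iso}.
\end{proof}

So the ten equivalent statements of the main theorem of \cite{EilersRuiz} are all true. As
is explained there, it follows that the unital flow moves do not generate
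diagonal-preserving isomorphism, contrary to a conjecture in \cite{EilersRuizMoves}.

\begin{rmk}
The hypothesis attached to condition (\ref{it:C}) is needed for both graphs, and it is
sharp for purely infinite simple algebras. Suppose that $C^*(E)$ is purely infinite and
simple and that the component of $E$ is finite. By \cite{Szymanski} and the
Kirchberg--Phillips theorem, $C^*(E)$ is stably isomorphic to the $C^*$-algebra of an
infinite strongly connected graph $F$. Condition (\ref{it:U}) fails for this pair, so $G_E$
and $G_F$ are not equivalent.
\end{rmk}

\begin{rmk}\label{rmk:open}
One would like (\ref{it:k})${\implies}$(\ref{it:G}) to hold for all graphs, and we have not
proved this. For arbitrary regular graphs, Section~\ref{sec:index} shows that a Morita
equivalence matches the finite components, and yields a row equivalence that is oriented
except possibly for the sign $\det U_S$ at those which are not cycles. This sign satisfies
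\[
\det(I-A_{\Gamma'})=\det(U_S)\det(I-A_\Gamma).
\]
So (\ref{it:G}) does follow whenever the matched components that are not cycles have equal
and nonzero determinants. Whether the sign can be $-1$ includes the question of whether
$L_k(E_2)$ and $L_k(E_{2-})$ are Morita equivalent, which we leave open.
\end{rmk}

\end{document}
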